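\documentclass[english]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\NN}{\mathfrak{N}}
\newcommand{\MM}{\mathfrak{M}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sht}{\mathrm{Sht}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\rk}{rk}

\newtheorem{introth}{Theorem}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{corollary}[subsubsection]{Corollary}
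\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{construction}[subsubsection]{Construction}
\theoremstyle{remark}
\newtheorem{example}[subsubsection]{Example}

\begin{document}

\title[Tau functions and the Stein property]{Tau functions and the Stein property for moduli spaces of local shtukas in equal characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hansen and Scholze conjecture that local Shimura varieties are Stein spaces. Over $\FF_q((z))$ the question has a much wider scope, since moduli spaces of local shtukas are rigid analytic spaces for arbitrary cocharacters and any number of legs.

We answer it for every reductive group, every isocrystal and all cocharacters. The spaces with one leg are Stein at every level. Those with several legs are Stein as long as no leg is a Frobenius translate of another, and for arbitrary fixed legs they are proper over Stein spaces. The proof constructs explicit global functions from Pl\"ucker coordinates on the affine Grassmannian. At parahoric level these generate a dense subalgebra of the ring of analytic functions.
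\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

Local Shimura varieties were proposed by Rapoport and Viehmann in \cite{RV} and constructed by Scholze and Weinstein in \cite{SW}. Hansen and Scholze conjecture that they are Stein spaces (\cite{Han} Conjecture 1.10). This is classical for the Lubin--Tate and Drinfeld towers, and Yang has recently proved it in \cite{Ya} for a basic $\GL_n$-tower in odd rank.

Over $F=\FF_q((z))$ their place is taken by the moduli spaces of local $G$-shtukas of Hartl and Viehmann \cite{HV1}, \cite{HV2}, Arasteh Rad and Hartl \cite{AH}, and, with several legs, Li-Huerta \cite{LH}. These are rigid spaces even when the cocharacters are not minuscule. So the question makes sense for singular spaces, for groups such as $E_8$, and for families in which the legs move. We know of no earlier answer beyond the cases which reduce to the Lubin--Tate and Drinfeld towers. In this paper we settle the question in equal characteristic. We make no claim about $p$-adic fields.

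Let $G$ be a connected reductive group over $F$ with a parahoric model $\GG$. Fix $b\in G(\overline{\FF}_q((z)))$ and conjugacy classes $\mu_1,\dots,\mu_n$ of cocharacters. The legs $\zeta_1,\dots,\zeta_n$ vary in a punctured open polydisc. For an analytic space $S$ over this polydisc and an open subgroup $U\subseteq\GG(O_F)$, let $\Sht_{U,S}$ be the moduli space of level $U$ over $S$ (see 1.4). We call the legs \emph{Frobenius disjoint} if $\zeta_i^{q^m}\neq\zeta_j$ for all $i,j$ and all $m\geq1$. This allows legs to coincide, and it is automatic for $n=1$.

\begin{introth}\label{thA}
(1) For $n=1$, the moduli space of local $G$-shtukas over the completed maximal unramified extension of the reflex field is Stein, at every compact open level $U\subseteq G(F)$.

(2) For any $n$, the space $\Sht_{U,S}$ is Stein if $S$ is Stein and the legs are Frobenius disjoint at every point of $S$. One can take for $S$ the whole Frobenius disjoint locus, or a single point of it.

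(3) On these spaces every coherent sheaf is generated by global sections and has no higher cohomology.
\end{introth}

The special fibers of the formal models are affine Deligne--Lusztig varieties, whose components are projective. The functions therefore have to be constructed on the generic fiber. Let $\LL$ be the determinant line bundle, pulled back from the affine Grassmannian. It is generated by Pl\"ucker sections $\theta_\Sigma$. Frobenius raises $\LL$ to its $q$-th power, and from this we deduce that $\LL^{1-q}$ is generated by the Pl\"ucker coordinates $s_\alpha$ of the period map. We call the products $\theta_\Sigma^{q-2}\theta_{\Sigma'}s_\alpha$ \emph{tau functions}.

\begin{introth}\label{thB}
Let $S$ be as in Theorem \ref{thA} (2), and let $U=\GG(O_F)$. Then the tau functions generate a dense $\OO(S)$-subalgebra of $\OO(\Sht_{U,S})$.
\end{introth}

The main step is holomorphic convexity. We attach a height $H$ to each point. The sections $s_\alpha$ can decay, but no faster than a fixed power of $H$. On the other hand, a lattice is stable under multiplication by $z$, and this forces suitably weighted Pl\"ucker sections to grow like $H^j$ for any prescribed $j$. So the tau functions control the height.

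For the remaining positions of the legs we prove the following.

\begin{introth}\label{thC}
Let $S$ be a point, with arbitrary nonzero legs. Then $\Sht_{U,S}$ admits a proper morphism to a Stein space. It need not be Stein if the legs are not Frobenius disjoint.
\end{introth}

Several ingredients have earlier sources. Line bundles are compared with their Frobenius pullbacks to prove affineness and quasi-affineness by Deligne and Lusztig (\cite{DL} \S9) and by Haastert \cite{Haa}. Yang \cite{Ya} builds functions from integral Hodge sections and period coordinates, and concludes with a finiteness argument. Tau functions go back to Sato and to Segal and Wilson \cite{SeW}, and were used over non-archimedean fields by Anderson \cite{An}. The construction of periods in section 2 is Dwork's trick, as used for local shtukas in \cite{GL} and \cite{Ha}. We repeat it because we need uniform estimates.

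\section{Preliminaries}

\subsection{Stein spaces}

Let $k=\overline{\FF}_q$, and let $K\supseteq k$ be a complete non-archimedean field with nontrivial absolute value. Fix $\varpi\in K$ with $0<|\varpi|<1$. An \emph{analytic space} is a separated strictly $K$-analytic Berkovich space which is a countable union of compact subsets. It need not be reduced. We identify it with the associated rigid or adic space when convenient.

\begin{proposition}\label{facts}
(1) If $X$ has no boundary, then every morphism of analytic spaces $X\to Y$ is boundaryless. Boundaryless morphisms include finite morphisms and are stable under composition and base change.

(2) A boundaryless morphism from a compact space to an affinoid is proper. If its fibers over rigid points are finite, it is finite.

(3) $X$ has no boundary if and only if, for every complete algebraically closed $C/K$ and every open valuation ring $C^+$ with $O_K\subseteq C^+\subseteq O_C$, every morphism $\Spa(C,O_C)\to X$ extends to $\Spa(C,C^+)$.
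\end{proposition}
\begin{proof}
For (1) see \cite{Be1} \S2.5 and \S3.1. For (2) see \cite{Be1} \S3.3 and \cite{BGR} \S9.6.3. Statement (3), and the agreement of the various notions of properness, are in \cite{Te} \S4; see also \cite{Hu} \S1.3 and \S8.3.
\end{proof}

\begin{definition}
An analytic space $X$ is \emph{Stein} if it is a union of affinoid domains $W_1\subseteq W_2\subseteq\cdots$ such that $W_m$ is a Weierstrass domain in $W_{m+1}$ and lies in $\Int(W_{m+1}/K)$.
\end{definition}

For a $K$-subalgebra $\TT\subseteq\OO(X)$ and a compact set $Q\subseteq X$, the \emph{$\TT$-hull} of $Q$ is the closed set
$$\widehat Q=\{x\in X: |f(x)|\leq\sup\nolimits_Q|f|\text{ for all }f\in\TT\}.$$
Suppose $X$ is Stein. Then it has no boundary, every compact set lies in some $W_m$, and $\OO(X)$ has dense image in $\OO(W_m)$. It follows that $W_m$ is its own $\OO(X)$-hull, so $\OO(X)$-hulls are compact. Coherent sheaves on $X$ are globally generated and acyclic by \cite{Ki}.

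We need a version of the classical criterion for Stein spaces; compare \cite{MP}.

\begin{lemma}\label{criterion}
Let $X$ have no boundary, and let $\TT\subseteq\OO(X)$ be a $K$-subalgebra for which the hull of every compact set is compact.

(1) If $X$ has no closed analytic subspace of positive dimension which is proper over $K$, then $X$ is Stein.

(2) Suppose that for every finite local $K$-algebra $R$, an $R$-valued point of $X$ is determined by the induced map $\TT\to R$. Then $X$ is Stein and $\TT$ is dense in $\OO(X)$.
\end{lemma}
\begin{proof}
For (1), let $Q$ be compact and let $\Omega$ be a relatively compact open neighborhood of $\widehat Q$. For $y\in\partial\Omega$ there is $f\in\TT$ with $\sup_Q|f|<|f(y)|$. Taking a power and scaling, we arrange $\sup_Q|f|<1<|f(y)|$. As $\partial\Omega$ is compact, there are $f_1,\dots,f_l\in\TT$ with $\max|f_i|<1$ on $Q$ and $\max|f_i|>1$ on $\partial\Omega$.

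The set $W=\Omega\cap\{\max|f_i|\leq1\}$ is compact, and it is open and closed in $\{\max|f_i|\leq 1\}$. So $(f_i)$ is a proper morphism from $W$ to the closed unit polydisc. Its fibers over rigid points are proper closed subspaces of $X$, hence finite. Thus the morphism is finite, $W$ is affinoid, and $Q\subseteq\Int(W/K)$.

If $W'\supseteq W$ is another affinoid domain, then $W$ is open and closed in the Weierstrass domain $W'\cap\{\max|f_i|\leq1\}$, so $W$ is a Weierstrass domain in $W'$. Write $X=\bigcup Q_m$ with $Q_m$ compact. We obtain $W_{m+1}$ by applying the construction to $W_m\cup Q_{m+1}$.

For (2), the functions on a connected reduced proper subspace form a finite extension of $K$. The hypothesis shows that such a subspace has finitely many $\overline K$-points. So (1) applies. Let $B$ be the closure of the image of $\TT$ in $\OO(W_m)$. By construction $\OO(W_m)$ is finite over a Tate algebra whose image lies in $B$. Hence $B$ is affinoid and $\OO(W_m)$ is finite over $B$.

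Let $\mathfrak n$ be a maximal ideal of $B$, and put $R=\OO(W_m)/\mathfrak n\OO(W_m)$. The two maps from $R$ to $R\otimes_{B/\mathfrak n}R$ agree on $\TT$. Applying the hypothesis to each local factor of the target, we see that they are equal. So $B/\mathfrak n\to R$ is surjective, and $B=\OO(W_m)$ by Nakayama's lemma. As $\OO(X)=\varprojlim\OO(W_m)$, the algebra $\TT$ is dense.
\end{proof}

\begin{lemma}\label{covers}
Let $\pi:X'\to X$ be finite. If $X$ is Stein, so is $X'$. If $\pi$ is a finite \'etale Galois cover and $X'$ is Stein, so is $X$.
\end{lemma}
\begin{proof}
For the first statement take the inverse images of the $W_m$. For the second, $X$ has no boundary by Proposition \ref{facts} (3), and it has no proper subspace of positive dimension because $X'$ has none. Let $Q\subseteq X$ be compact, let $x$ be in its $\OO(X)$-hull, and let $\pi(x')=x$. For $f\in\OO(X')$, the $i$-th elementary symmetric function $a_i$ of the conjugates of $f$ satisfies
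$$|a_i(x)|\leq\sup\nolimits_Q|a_i|\leq(\sup\nolimits_{\pi^{-1}Q}|f|)^i.$$
Hence $|f(x')|\leq\sup_{\pi^{-1}Q}|f|$. So the hull of $Q$ lies in the image of the hull of $\pi^{-1}Q$, and Lemma \ref{criterion} (1) applies.
\end{proof}

\subsection{Lattices and determinant lines}

Our reference is \cite{Zhu} \S1.1 and \S1.5. Fix $h\geq1$. A \emph{lattice} over an $\FF_q$-algebra $R$ is a finite projective $R[[z]]$-submodule $L\subseteq R((z))^h$ with $L[1/z]=R((z))^h$. Put $L_0=R[[z]]^h$. If $L'\subseteq L$ are lattices, then $L/L'$ is a finite projective $R$-module.

The functor of lattices on $k$-algebras is the affine Grassmannian $\Gr=\bigcup_D\Gr_D$. Here $\Gr_D$ is defined by $z^DL_0\subseteq L\subseteq z^{-D}L_0$, and is a closed subscheme of the scheme of direct summands of $z^{-D}L_0/z^DL_0$. The \emph{degree}
$$d(L)=\rk(L_0/z^DL_0)-\rk(L/z^DL_0)$$
is locally constant. Over a field, $d(gL_0)$ is the order of $\det g$.

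For two lattices put
$$\det(L|L')=\det\nolimits_R(L/L'')\otimes\det\nolimits_R(L'/L'')^{-1},$$
where $L''$ is any lattice contained in both. This invertible $R$-module is canonically independent of $L''$, and its formation commutes with base change. There are canonical isomorphisms
$$\det(L_1|L_2)\otimes\det(L_2|L_3)\cong\det(L_1|L_3),\qquad \det(\gamma L|\gamma L')\cong\det(L|L')$$
for $\gamma\in\GL_h(R((z)))$.

Let $\sigma$ be the $q$-th power map on $R$. We extend it to series by $\sigma(z)=z$, and write $\sigma L$ for the base change of $L$ along $\sigma$. Thus $\sigma(gL_0)=\sigma(g)L_0$ and
$$\det(\sigma L|L_0)\cong\det(L|L_0)^{\otimes q}.$$

\subsection{Spaces of bounded lattices}

Let $\Lambda=k[[\xi_1,\dots,\xi_n]]$, with maximal ideal $\mm$. Fix $\zeta_1,\dots,\zeta_n\in\mm$ and $b\in\GL_h(k((z)))$, and put
$$P=\prod_{i=1}^n(z-\zeta_i),\qquad b_m=b\,\sigma(b)\cdots\sigma^{m-1}(b).$$
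If $\mm$ is nilpotent in a $\Lambda$-algebra $R$, then $P$ is a unit of $R((z))$.

\begin{definition}
A \emph{space of bounded lattices} is a closed subfunctor $\NN$ of $\Gr\times\Spf\Lambda$ such that, for some $N\geq1$, all its points satisfy
\begin{equation}\label{bound}
P^NL\subseteq b\sigma L\subseteq P^{-N}L.\tag{$*$}
\end{equation}
We write $\NN_D$ for the projective $k$-scheme $\NN\cap(\Gr_D\times\Spec\Lambda/\mm^D)$.
\end{definition}

The next statement is proved by the method of \cite{RZ} Chapter 2 and \cite{HV1} Theorem 6.3. We give the argument in the generality that we use.

\begin{proposition}\label{representable}
The functor $\NN$ is a separated formal scheme. It is covered by open subschemes $\Spf A$, where $A$ is a quotient of a ring $k[X_1,\dots,X_a][[T_1,\dots,T_c]]$ and the ideal of definition $I=(T_1,\dots,T_c)$ contains $\mm$.
\end{proposition}
\begin{proof}
The reduced ind-scheme $\NN_\red$ is closed in the locus $z^{nN}L\subseteq b\sigma L\subseteq z^{-nN}L$. By \cite{HV1} Corollary 6.5, closed affine Deligne--Lusztig varieties are schemes locally of finite type, so $\NN_\red$ is such a scheme. An affine open $Y\subseteq\NN_\red$ lies in some $\NN_{D_0}$. For $D\geq D_0$ let $\Spec A_D$ be the open subscheme of $\NN_D$ with underlying space $Y$. Put $A=\varprojlim A_D$ and $I=\ker(A\to\OO(Y))$.

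We show that the closure $I_m$ of $I^m$ is open. Choose $l$ with $q^l\geq m$. On $A_D/I^mA_D$ the map $\sigma^l$ factors through $\OO(Y)$, so $\sigma^lL\in\Gr_{D_0}$. Iterating \eqref{bound} gives
$$W^Nb_l\sigma^lL\subseteq L\subseteq W^{-N}b_l\sigma^lL,\qquad W=P\,\sigma(P)\cdots\sigma^{l-1}(P).$$
Since $\mm^m$ vanishes in this ring, the pole order of $W^{-1}$ is bounded independently of $D$. So $\Spec A_D/I^mA_D$ lies in a fixed $\NN_{D_1}$, and $I_m$ is open.

The $I_m$ form a basis of neighborhoods of $0$, because $I$ is nilpotent in each $A_D$. Choose $X_i\in A$ lifting generators of $\OO(Y)$, and $T_i\in I$ generating $I/I_2$. The monomials of degree $m$ in the $T_i$ generate $I_m/I_{m+1}$. By completeness $k[X][[T]]\to A$ is surjective and maps $(T)^m$ onto $I_m$. Separatedness is inherited from $\Gr$.
\end{proof}

We call such a $\Spf A$ a \emph{chart} if the universal lattice is free on it. The irreducible components of $\NN_\red$ are projective and countable in number, so $\NN$ has a countable, locally finite cover by charts.

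The equations of a chart define a closed subspace of the product of a closed and an open unit polydisc over $K$. These spaces glue to an analytic space $\NN^\an$, the generic fiber of $\NN\widehat\otimes_kO_K$ (compare \cite{Be2} \S1). Its points with values in a complete extension $C$ of $K$ are the $k$-morphisms $\Spf O_C\to\NN$. A vector bundle on $\NN$ gives a vector bundle on $\NN^\an$. Its fiber at such a point contains a natural $O_C$-lattice, and $\|\cdot\|$ denotes the norm with this unit ball.

Let $S$ be an analytic space over the open polydisc $(\Spf\Lambda)^\an$ on which no $\zeta_i$ vanishes. We put
$$\NN_S=\NN^\an\times_{(\Spf\Lambda)^\an}S.$$
If $n=1$, $K=k((\xi_1))$ and $S$ is the tautological point, this is the usual generic fiber of $\NN$ over $\Lambda$.

\subsection{Moduli spaces of local shtukas}

Let $G$, $\GG$, $b$ and $\mu_i$ be as in the introduction. Let $k((\xi_i))$ be the completed maximal unramified extension of the reflex field of $\mu_i$, and let $\zeta_i\in k[[\xi_i]]$ be the image of $z$. Let $\Fl_\GG=LG/L^+\GG$ be the affine flag variety.

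\begin{proposition}\label{embedding}
There is a representation $\rho:\GG\to\GL_h$ over $\FF_q[[z]]$ inducing a closed immersion $\Fl_\GG\to\Gr$.
\end{proposition}
\begin{proof}
By \cite{PR} Proposition 1.3 and the proof of Theorem 1.4, there is a $\rho$ inducing an immersion. It is closed because $\Fl_\GG$ is ind-projective (\cite{Ri} Theorem A).
\end{proof}

In the Beilinson--Drinfeld Grassmannian of $\GG$ over $\Lambda$, take the closure of the product of the Schubert varieties of the $\mu_i$. Its completion along $\mm$ is a closed $L^+\GG$-stable subfunctor $Z\subseteq\Fl_\GG\times\Spf\Lambda$. The closure is quasi-compact, so there is an $N$ such that $P^N\rho(y)^{\pm1}$ has entries in $R[[z]]$ whenever $y\in G(R((z)))$ represents a point of $Z$. These are the only properties of $Z$ that we use.

\begin{proposition}
The Rapoport--Zink space of local $\GG$-shtukas bounded by $Z$, with a quasi-isogeny to the local shtuka defined by $b$, is the closed subfunctor
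$$\MM=\{g\in\Fl_\GG\times\Spf\Lambda:\ g^{-1}b\sigma(g)\in Z\}.$$
\end{proposition}
\begin{proof}
This is rigidity of quasi-isogenies. See \cite{HV1} Theorem 6.2, \cite{AH} Theorem 4.4, and \cite{LH} for several legs.
\end{proof}

By Proposition \ref{embedding}, $\MM$ is a space of bounded lattices for $\rho(b)$. We put $\Sht_{\GG(O_F),S}=\MM_S$. Since the $\zeta_i$ are invertible on $S$, the universal shtuka is \'etale at $z=0$. Its trivializations modulo powers of $z$ give a finite \'etale cover $\Sht_{U,S}\to\MM_S$ for each open $U\subseteq\GG(O_F)$. For one leg the tower is extended in \cite{HV2} to all compact open $U\subseteq G(F)$. If $U'$ is open and normal in $U$, the transition map is a finite \'etale Galois cover.

\section{Periods of bounded lattices}

From now until the end of 4.2, $\NN$ is a space of bounded lattices, $S$ is Stein, and the legs are nonzero and Frobenius disjoint on $S$. We put $M=\NN_S$, and write $M^d$ for the open and closed part on which the lattice has degree $d$.

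\subsection{Convergence on annuli}

Let $\Spf A$ be a chart. The ring $\widetilde A=\varprojlim(A/I^m)((z))$ consists of the series $\sum_{i\in\mathbb Z}a_iz^i$ with $a_i\to0$ as $i\to-\infty$. A basis of the universal lattice is a matrix $g\in\GL_h(\widetilde A)$. Put
$$\tau=g^{-1}b\sigma(g).$$
By \eqref{bound}, the matrices $P^N\tau^{\pm1}$ have entries in $A[[z]]$.

Let $R$ be a Banach $K$-algebra with a $k$-homomorphism $A\to R$. Assume that the elements of $A$ have norm at most $1$, and those of $I$ have norm at most some $\varepsilon<1$. There are two cases of interest. One is the completed residue field of a point of $M$ over the chart. The other is the algebra of an affinoid domain of $M$ over the chart, with the quotient norm for a surjection $K\langle X,\varepsilon^{-1}T,Y\rangle\to R$.

For $f=\sum a_iz^i$ put $|f|_r=\sup\|a_i\|r^i$. For matrices and vectors we take the maximum over the entries. For $0<r\leq1$ let $\A_r(R)$ be the ring of series with bounded coefficients such that $\|a_i\|r^i\to0$ as $i\to-\infty$. It is complete for $\max(|\cdot|_1,|\cdot|_r)$, and $\sigma$ maps it to $\A_{r^q}(R)$. There is a natural map $\widetilde A\to\A_1(R)$.

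\begin{lemma}\label{convergence}
If $\max\|\zeta_i\|<r<1$, then $g\in\GL_h(\A_r(R))$. Moreover $|g|_r$ is bounded by a constant which depends on the chart, $g$, $r$ and $\varepsilon$, but not on $R$.
\end{lemma}
\begin{proof}
The additive operator $\Phi(y)=b\sigma(y)\tau^{-1}$ fixes $g$. Choose a matrix $g_0$ over $A[[z]][1/z]$ with $g_0\equiv g$ modulo $I$. Then $\Delta=P^N(\Phi(g_0)-g_0)$ has entries in $z^{-c}I[[z]]$ for some $c\geq0$, and
$$\Phi^{m+1}(g_0)-\Phi^m(g_0)=b_m\,\sigma^m(P)^{-N}\sigma^m(\Delta)\,\sigma^{m-1}(\tau^{-1})\cdots\tau^{-1}.$$
The geometric series shows that $\sigma^i(P)^{-1}\in\A_r(R)$, with $|\sigma^i(P)^{-1}|_r\leq r^{-n}$. So the difference has $|\cdot|_1\leq\varepsilon^{q^m}$ and
$$|\Phi^{m+1}(g_0)-\Phi^m(g_0)|_r\leq(|b|_r\,r^{-nN})^m\,r^{-nN-c}\,\varepsilon^{q^m}.$$
Therefore $\Phi^m(g_0)$ converges over $\A_r(R)$, with a bound of the required kind. The limit is $g$, because $|\Phi^m(g_0-g)|_1\leq\varepsilon^{q^m}$. The same argument applies to $g^{-1}$, which is fixed by $y\mapsto\tau\sigma(y)b^{-1}$.
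\end{proof}

\begin{definition}
Let $x\in M$ have completed residue field $C$, and put $L_x=g(x)O_C[[z]]^h$. For $\max|\zeta_i(x)|<r<1$, the \emph{height} of $x$ is
$$H_r(x)=\max(1,|g(x)|_r).$$
\end{definition}

This does not depend on the chart or the basis, since $|g(x)|_r=\sup_{v\in L_x}|v|_r$.

\begin{corollary}\label{height}
(1) $H_r$ is bounded on every compact set on which $\max|\zeta_i|<r$.

(2) For $x\in M^d$ we have $|g(x)^{-1}|_r\leq r^{-d}H_r(x)^{h-1}$.
\end{corollary}
\begin{proof}
A compact set is covered by finitely many affinoid domains lying over charts, and on each of them one $\varepsilon$ works for all points. This gives (1).

For (2), the reduction of $\det g(x)$ modulo the maximal ideal of $O_C$ has order $d$. So its coefficient of $z^d$ is a unit, and $|\det g(x)|_r\geq r^d$. The norm $|\cdot|_r$ is multiplicative on $\A_r(C)$, and Cramer's rule gives the inequality.
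\end{proof}

\subsection{The trivialization at the legs}

Consider the vector bundle
$$V=b\sigma L/P^{2N}b\sigma L$$
on $\NN$. On a chart, the basis $b\sigma(g)$ identifies it with $(A[z]/P^{2N})^h$, by Weierstrass division. We now trivialize $V$ on all of $M$.

\begin{construction}
Let $R$ be an affinoid algebra or a field as in 2.1, and put $B_R=R[z]/(P^{2N})$. Let $\delta>0$ be a lower bound for the $|\zeta_i|$ on the spectrum of $R$. In $B_R$ the element $z$ is a topologically nilpotent unit, and $z^{-1}$ has spectral radius at most $\delta^{-1}$. So for $r'<\delta$ there is an evaluation homomorphism $\A_{r'}(R)\to B_R$.

As the legs are Frobenius disjoint, $\sigma^i(P)$ is a unit of $B_R$ for $i\geq1$. Hence $\sigma^i(\tau)$, which is invertible over $A[[z]][1/\sigma^i(P)]$, has an image in $\GL_h(B_R)$. Choose $r$ as in Lemma \ref{convergence} and $m\geq1$ with $r^{q^m}<\delta$. Define
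\begin{equation}\label{period}
\Pi=b_m\,\sigma^m(g)\,\sigma^{m-1}(\tau^{-1})\cdots\sigma(\tau^{-1})\in\GL_h(B_R).\tag{$**$}
\end{equation}

The identity $\sigma^m(g)=\sigma^m(b)\sigma^{m+1}(g)\sigma^m(\tau^{-1})$ holds over $\A_{r^{q^m}}(R)$. So $\Pi$ does not depend on $m$, and it is compatible with change of $R$. Replacing $g$ by $gu$ with $u\in\GL_h(A[[z]])$ replaces $\Pi$ by $\Pi\sigma(u)$. Therefore the maps $b\sigma(g)w\mapsto\Pi w$ glue to an $\OO_M[z]$-linear isomorphism
$$\Pi:V|_M\stackrel{\sim}{\longrightarrow}(\OO_M[z]/P^{2N})^h.$$
\end{construction}

At a point $x$ with completed residue field $C$, we give $B_C$ the norm with unit ball $O_C[z]/(P^{2N})$. We write $\|\Pi(x)^{\pm1}\|$ for the resulting operator norms.

\begin{proposition}\label{period bound}
Let $S_0\subseteq S$ be compact, let $\max_{i}\sup_{S_0}|\zeta_i|<r<1$, and let $d\in\mathbb Z$. There are constants $a,c\geq1$ such that
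$$\|\Pi(x)^{\pm1}\|\leq c\,H_r(x)^a$$
for all $x\in M^d$ lying over $S_0$.
\end{proposition}
\begin{proof}
Choose one lower bound $\delta$ on $S_0$, and one $m$ with $r'=r^{q^m}<\delta$. All constants below are uniform over $S_0$.

Let $y$ be a unit of $B_C$ with $\|y\|\leq1$. By the Cayley--Hamilton theorem, $\|y^{-1}\|\leq|\mathrm{Nm}_{B_C/C}(y)|^{-1}$. The norms of $z$ and of $\sigma^i(P)$, for $1\leq i<m$, are nowhere vanishing functions on $S$. So $\|z^{-1}\|$ and $\|\sigma^i(P)^{-1}\|$ are bounded. Hence the factors $b_m^{\pm1}$ and $\sigma^i(\tau)^{\pm1}$ in \eqref{period} are bounded.

Let $\zeta$ be a leg of smallest absolute value at $x$. In $B_C$ the element $\zeta/z$ is a root of the monic polynomial $\prod_i(Y-\zeta/\zeta_i)^{2N}\in O_C[Y]$. So all its powers are $O_C$-linear combinations of the first $2Nn$. This gives $\|z^{-l}\|\leq c_1\delta^{-l}$ for all $l\geq0$. Thus the image of any $f\in\A_{r'}(C)$ has norm at most $c_1\max(|f|_1,|f|_{r'})$.

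Finally $|\sigma^m(g^{\pm1})|_1\leq1$ and $|\sigma^m(g^{\pm1})|_{r'}=|g^{\pm1}|_r^{q^m}$. The proposition follows from Corollary \ref{height} (2).
\end{proof}

\section{Tau functions}

\subsection{Pl\"ucker sections}

Let $\LL$ be the line bundle $\det(L|L_0)^{-1}$ on $\Gr$. We use the same letter for its pullbacks.

Order $\II=\mathbb Z\times\{1,\dots,h\}$ lexicographically. For $t=(i,a)\in\II$ put $\deg t=i$, and let $v_t$ be the coefficient of $z^i$ in the $a$-th entry of a vector $v$. For a finite set $T\subseteq\II$ put $\deg T=\sum_{t\in T}\deg t$. Let $\II_D=\{t:\deg t\geq D\}$. The letter $\Sigma$ always denotes a set with $\II_D\subseteq\Sigma\subseteq\II_{-D}$ for large $D$.

\begin{definition}
Let $L$ be a lattice of constant degree over $R$, and let $D$ be large for both $L$ and $\Sigma$. The section $\theta_\Sigma$ of $\LL$ is the determinant of the coordinate projection
$$L/z^DL_0\longrightarrow R^{\Sigma\setminus\II_D}$$
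if the two sides have the same rank, and is zero otherwise. We use the ordered standard bases of the target and of $L_0/z^DL_0$.
\end{definition}

This does not depend on $D$, so $\theta_\Sigma$ is a section of $\LL$ on $\Gr$, and hence on $\NN$ and $M$. It is supported on the lattices of one degree, determined by $\Sigma$. On $\Gr_D$ it vanishes unless $\II_D\subseteq\Sigma\subseteq\II_{-D}$, and the remaining $\theta_\Sigma$ are the usual Pl\"ucker coordinates. In particular they generate $\LL$ and embed $\Gr_D$ in a projective space.

\begin{lemma}\label{minors}
Let $T\subseteq\II$ have $j$ elements. For every $x\in M$,
$$\sup_{\Sigma\supseteq T}\|\theta_\Sigma(x)\|=\sup_{v^1,\dots,v^j\in L_x}\big|\det(v^i_t)_{1\leq i\leq j,\ t\in T}\big|.$$
\end{lemma}
\begin{proof}
Trivialize $\LL$ over $O_C$. It suffices to show that the two families generate the same ideal of $R=O_C/\varpi^m$, for every $m$. Let $L$ be the lattice over $R$ given by $x$. Choose $D$ such that $L\in\Gr_D$, that $T\subseteq J=\II_{-D}\setminus\II_D$, and that the free module $\overline L=L/z^DL_0$ has rank $e\geq j$.

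As $\overline L$ is a direct summand of $R^J$, the coordinate forms $\lambda_t$ with $t\in J$ generate its dual $\overline L^\vee$. The determinants on the right generate the ideal of coefficients of $\lambda_T=\bigwedge_{t\in T}\lambda_t\in\bigwedge^j\overline L^\vee$. The pairing of $\bigwedge^j\overline L^\vee$ with $\bigwedge^{e-j}\overline L^\vee$ is perfect. So this ideal is also generated by the $\lambda_T\wedge\lambda_{T'}$, where $T'\subseteq J\setminus T$ has $e-j$ elements. Up to sign these are the $\theta_\Sigma$ with $\Sigma=T\cup T'\cup\II_D$, and all other $\theta_\Sigma$ with $\Sigma\supseteq T$ vanish.
\end{proof}

The next estimate is the main point of the paper. The exponent $j$ is arbitrary, while the line bundle $\LL$ stays the same.

\begin{proposition}\label{growth}
Let $x\in M$ and $\max|\zeta_i(x)|<r<1$. For every $j\geq1$,
$$r^{j(j-1)/2}\,|g(x)|_r^{\,j}\ \leq\ \sup_{\#T=j}\ \sup_{\Sigma\supseteq T}\ r^{\deg T}\|\theta_\Sigma(x)\|\ \leq\ |g(x)|_r^{\,j}.$$
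\end{proposition}
\begin{proof}
Every $v\in L_x$ has $|v_t|\leq|g(x)|_r\,r^{-\deg t}$. With Lemma \ref{minors} this gives the upper bound.

For the lower bound, let $v$ be a column of $g(x)$ whose $a$-th entry $f=\sum f_iz^i$ has $|f|_r=|g(x)|_r$. Let $i_0$ be the smallest index with $|f_{i_0}|r^{i_0}=|f|_r$. Then
$$|f_{i_0+l}|\,r^l\leq|f_{i_0}|\quad\text{for all }l,$$
and the inequality is strict for $l<0$.

Take the vectors $v,zv,\dots,z^{j-1}v$ of $L_x$, and the set $T=\{(i_0+l,a):0\leq l<j\}$. The corresponding matrix is $(f_{i_0+l'-l})_{0\leq l,l'<j}$. In each term of its determinant the differences $l'-l$ add up to $0$. For a nontrivial permutation one of them is negative. So the diagonal term strictly dominates, and the determinant has absolute value $|f_{i_0}|^j$. As $\deg T=ji_0+j(j-1)/2$, Lemma \ref{minors} gives the lower bound.
\end{proof}

\subsection{Sections of a negative power}

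By \eqref{bound} we have vector bundles
$$E=P^NL/P^{2N}b\sigma L\subseteq V,\qquad V'=b\sigma L/P^Nb\sigma L=V/P^NV$$
on $\NN$. The quotient $V/E=b\sigma L/P^NL$ is locally free, so $E$ is locally a direct summand of $V$.

\begin{lemma}\label{frobenius}
There is an isomorphism $\LL^{1-q}\cong(\det E)^{-1}\otimes\det V'$ on $\NN$.
\end{lemma}
\begin{proof}
Choose a basis of the $k$-line $\det(bL_0|L_0)$. By 1.2,
$$\det(b\sigma L|L_0)\cong\det(b\sigma L|bL_0)\cong\det(\sigma L|L_0)\cong\LL^{-q}.$$
So $\det(L|b\sigma L)\cong\LL^{q-1}$. Dividing by $P^N$ we get
$$\det E\cong\det(L|P^Nb\sigma L)\cong\det(L|b\sigma L)\otimes\det V'\cong\LL^{q-1}\otimes\det V'.$$
All these isomorphisms commute with base change, so they are defined on $\NN$.
\end{proof}

The isomorphism preserves the norms at all points of $M$, since it comes from $\NN$.

\begin{construction}
On $M$, the map $\Pi$ and the monomial bases trivialize $V$ and $V'$. Let $\eta$ be the resulting generator of $\det V'$. For a subset $\alpha$ of the basis of $V$, let $p_\alpha$ be the corresponding Pl\"ucker coordinate of the subbundle $E$. It is a section of $(\det E)^{-1}$, taken to be zero where $\#\alpha\neq\rk E$. Put
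$$s_\alpha=p_\alpha\otimes\eta\in H^0(M,\LL^{1-q}),\qquad\|s(x)\|=\max_\alpha\|s_\alpha(x)\|.$$
The finitely many sections $s_\alpha$ generate $\LL^{1-q}$.
\end{construction}

\begin{lemma}\label{decay}
Let $S_0$, $r$ and $d$ be as in Proposition \ref{period bound}. There are $a,c\geq1$ such that
$$c^{-1}H_r(x)^{-a}\leq\|s(x)\|\leq c\,H_r(x)^a$$
for all $x\in M^d$ lying over $S_0$.
\end{lemma}
\begin{proof}
Let $\beta\geq1$ be the larger of $\|\Pi(x)^{\pm1}\|$, and let $e=2Nnh$ be the rank of $V$. An $O_C$-basis of $E_x$ extends to one of $V_x$, so its exterior product $w$ has norm $1$. Now $\max_\alpha\|p_\alpha(x)\|$ is the norm of the image of $w$ under $\Pi(x)$, and so lies between $\beta^{-e}$ and $\beta^e$. The same bounds hold for $\|\eta(x)\|$, which is the inverse of the absolute value of the determinant of $\Pi(x)$ on $V'$. We conclude by Proposition \ref{period bound}.
\end{proof}

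\subsection{The algebra of tau functions}

\begin{definition}
The \emph{tau functions} are
$$t_{\Sigma,\Sigma',\alpha}=\theta_\Sigma^{q-2}\,\theta_{\Sigma'}\,s_\alpha\in\OO(M).$$
We write $t_{\Sigma,\alpha}$ for $t_{\Sigma,\Sigma,\alpha}=\theta_\Sigma^{q-1}s_\alpha$, and $\TT$ for the $\OO(S)$-subalgebra of $\OO(M)$ generated by all tau functions.
\end{definition}

\begin{proposition}\label{separation}
Let $R$ be a finite local $K$-algebra. Two $R$-valued points $x,x'$ of $M$ which induce the same map $\TT\to R$ are equal.
\end{proposition}
\begin{proof}
The two points have the same image in $S$, since both images lie in an affinoid domain whose algebra contains a dense image of $\OO(S)$.

The points come from homomorphisms $A\to R$ and $A'\to R$ of charts, with bounded images. Choose an open bounded $O_K$-subalgebra $R_0\subseteq R$ containing both images. It is $\varpi$-adically complete. It is local, because the local ring of power-bounded elements of $R$ is integral over it. We get two morphisms $\Spf R_0\to\NN$. After trivializing the two pullbacks of $\LL$, the families $(\theta_\Sigma(x))$ and $(\theta_\Sigma(x'))$ lie in $R_0$, and each contains a unit.

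Choose $\Sigma_0$ with $\theta_{\Sigma_0}(x)\in R_0^\times$, and $\alpha$ with $t_{\Sigma_0,\alpha}(x)\in R^\times$. Then $t_{\Sigma_0,\alpha}(x')\in R^\times$ too. At both points
$$\theta_\Sigma/\theta_{\Sigma_0}=t_{\Sigma_0,\Sigma,\alpha}/t_{\Sigma_0,\alpha}.$$
Hence $\theta_\Sigma(x')=u\,\theta_\Sigma(x)$ for all $\Sigma$, with $u=\theta_{\Sigma_0}(x')/\theta_{\Sigma_0}(x)\in R_0$. As some $\theta_\Sigma(x')$ is a unit of $R_0$, so is $u$. By the Pl\"ucker embedding the two lattices agree over every $R_0/\varpi^m$. Since $\NN$ is a subfunctor of $\Gr\times\Spf\Lambda$, we get $x=x'$.
\end{proof}

\section{Geometry of the generic fibers}

\subsection{Boundary and compactness}

\begin{lemma}\label{no boundary}
The space $M$ has no boundary.
\end{lemma}
\begin{proof}
Since $S$ has no boundary, by Proposition \ref{facts} (1) it suffices to treat $\NN^\an$. We use Proposition \ref{facts} (3). Consider a morphism $\Spf O_C\to\NN$ and a valuation ring $C^+$ as there. Let $\kappa$ be the residue field of $O_C$. Then $C^+$ is the inverse image of a valuation ring $\kappa^+\subseteq\kappa$ containing $k$.

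The $\kappa$-point lies in some projective scheme $\NN_D$, so it extends to $\Spec\kappa^+$. A chart $\Spf A$ which contains the image of the closed point of $\Spec\kappa^+$ contains the whole image. The given morphism is then a map $A\to O_C$ whose reduction lands in $\kappa^+$. So it lands in $C^+$, and this is the required extension.
\end{proof}

\begin{lemma}\label{compact}
Let $S_0$, $r$ and $d$ be as in Proposition \ref{period bound}, and let $B\geq1$. The set of $x\in M^d$ over $S_0$ with $H_r(x)\leq B$ is relatively compact in $M$.
\end{lemma}
\begin{proof}
By Corollary \ref{height} (2), we have $|g(x)^{\pm1}|_r\leq B'$ for a constant $B'$. So the coefficients of $z^{-l}$ in $g(x)^{\pm1}$ have absolute value at most $B'r^l$. Choose $D$ such that $B'r^D\leq|\varpi|$, and such that $|\xi_i|^D\leq|\varpi|$ on $S_0$ for all $i$. Then $\Spec O_C/\varpi\to\NN$ factors through $\NN_D$.

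Cover $\NN_D$ by finitely many charts. There is an $e$ such that $I^e$ vanishes on $\NN_D$ in each of them. The point $x$ lies over one of these charts and satisfies $|T_i(x)|^e\leq|\varpi|$ for all $i$. These inequalities define an affinoid domain of $\NN^\an$. As $S_0$ lies in an affinoid domain of $S$, our set lies in finitely many affinoid domains of $M$.
\end{proof}

\subsection{The Stein property}

\begin{proposition}\label{convexity}
The $\TT$-hull $\widehat Q$ of every compact set $Q\subseteq M$ is compact.
\end{proposition}
\begin{proof}
Since $\TT$ contains the image of $\OO(S)$, the set $\widehat Q$ lies over the hull $S_0$ of the image of $Q$ in $S$. This hull is compact. Fix $r$ with $\max_i\sup_{S_0}|\zeta_i|<r<1$.

The set $Q$ meets only finitely many $M^d$. Suppose $x\in M^d$ and $Q\cap M^d=\emptyset$. Some $t_{\Sigma,\alpha}$ is nonzero at $x$. This function is supported on $M^d$, so it vanishes on $Q$, and $x\notin\widehat Q$. Thus $\widehat Q$ lies in the same finitely many $M^d$. Choose $a$ and $c$ as in Lemma \ref{decay}, valid for all of these $d$. By Corollary \ref{height} (1), choose $B$ with $H_r\leq B$ on $Q$.

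Now fix $j$ with $j(q-1)>a$. Let $\#T=j$ and $\Sigma\supseteq T$. The upper bounds in Proposition \ref{growth} and Lemma \ref{decay} give
$$r^{(q-1)\deg T}\,|t_{\Sigma,\alpha}(x)|\leq c\,B^{j(q-1)+a}$$
for all $x\in Q$. By definition of the hull, the same inequality holds for all $x\in\widehat Q$.

Take the supremum over $T$, $\Sigma$ and $\alpha$, and use the lower bounds in the same two statements. For $x\in\widehat Q$ we obtain
$$r^{(q-1)j(j-1)/2}\,|g(x)|_r^{\,j(q-1)}\cdot c^{-1}H_r(x)^{-a}\leq c\,B^{j(q-1)+a}.$$
Either $H_r(x)=1$ or $H_r(x)=|g(x)|_r$. Since $j(q-1)>a$, it follows that $H_r$ is bounded on $\widehat Q$. So the closed set $\widehat Q$ is compact by Lemma \ref{compact}.
\end{proof}

\begin{theorem}\label{main}
Let $\NN$ be a space of bounded lattices. Let $S$ be a Stein space on which the legs are nonzero and Frobenius disjoint. Then $\NN_S$ is Stein, and $\TT$ is dense in $\OO(\NN_S)$.
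\end{theorem}
\begin{proof}
The hypotheses of Lemma \ref{criterion} (2) hold by Lemma \ref{no boundary}, Proposition \ref{convexity} and Proposition \ref{separation}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thA} and \ref{thB}]
Apply Theorem \ref{main} to the space $\MM$ of 1.4. This gives Theorem \ref{thB}, and shows that $\Sht_{\GG(O_F),S}$ is Stein. By Lemma \ref{covers}, so is $\Sht_{U,S}$ for open $U\subseteq\GG(O_F)$. For $n=1$, take $K=k((\xi_1))$ and the tautological point. An arbitrary compact open $U\subseteq G(F)$ has a normal open subgroup contained in $\GG(O_F)$, and the second part of Lemma \ref{covers} applies. Statement (3) of Theorem \ref{thA} is then Kiehl's theorem \cite{Ki}.

It remains to see that the whole Frobenius disjoint locus $S^\circ$ is Stein. On a compact subset of the punctured polydisc, $\zeta_i^{q^m}-\zeta_j$ has no zero for large $m$. So $S^\circ$ is open in the polydisc, has no boundary, and contains no proper subspace of positive dimension. Let $Q\subseteq S^\circ$ be compact. On its hull, each of the functions $\xi_i$, $\zeta_i^{-1}$ and $(\zeta_i^{q^m}-\zeta_j)^{-1}$ is bounded by its supremum on $Q$. These inequalities define a compact subset of the polydisc which is contained in $S^\circ$. Now apply Lemma \ref{criterion} (1).
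\end{proof}

\subsection{Legs in the same Frobenius orbit}

We now let $S$ be a $K$-point of the polydisc at which the $\zeta_i$ are nonzero, with no further condition.

\begin{example}\label{example}
Take $\GG=\GL_2$, $b=1$, $\mu_1=(0,-1)$ and $\mu_2=(1,0)$, and restrict to $\zeta_2=\zeta_1^q$. For a line $\ell$ in $L_0/(z-\zeta_1)L_0$, let $L_\ell\subseteq L_0$ be its inverse image. Then
$$L_\ell\subseteq L_0\supseteq\sigma L_\ell,$$
and the two quotients are invertible modules supported at $\zeta_1$ and $\zeta_2$ respectively. So $L_\ell$ is a point of $\MM$. We obtain an embedding of $\mathbb P^1$ in $\MM_S$. Hence $\Sht_{U,S}$ contains a proper curve, and is not Stein, at every level.
\end{example}

\begin{proposition}\label{merge}
For every space of bounded lattices $\NN$, the space $\NN_S$ admits a proper morphism to a Stein space.
\end{proposition}
\begin{proof}
The idea is to move all legs in one Frobenius orbit to the same point. Call two legs equivalent if, in $K$, one is a $q^m$-th power of the other for some $m\geq0$. Choose $m_i\geq0$ such that $\zeta_i'=\zeta_i^{q^{m_i}}$ equals, in $K$, a leg of smallest absolute value in the class of $\zeta_i$. Then the $\zeta'_i$ are Frobenius disjoint on $S$. In $\Lambda[z]$ put
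$$P'=\prod_i(z-\zeta_i'),\qquad P_1=\prod_i\prod_{0\leq l<m_i}(z-\zeta_i^{q^l}).$$
Then $W=P_1P'$ equals $P\sigma(P_1)$. The set $Y\subseteq K$ of roots of $P_1$ contains no root of $P'$. Put $N'=nN(\#Y+1)$.

Let $\NN''$ be the space of all lattices $L'$ with
\begin{equation}\label{newbound}
P'^{\,N'}L'\subseteq b\sigma L'\subseteq P'^{\,-N'}L'.\tag{$*'$}
\end{equation}
It is a space of bounded lattices for the legs $\zeta_i'$, so $\NN''_S$ is Stein by Theorem \ref{main}. Let $\NN'$ be the functor of pairs $(L,L')\in\NN\times_\Lambda\NN''$ with
$$P_1^{N'}L\subseteq L'\subseteq P_1^{-N'}L.$$
It is a closed formal subscheme of the Grassmannian of $P_1^{-N'}L/P_1^{N'}L$ over $\NN$, and similarly over $\NN''$. So $\NN'_S\to\NN''_S$ is proper. It suffices to show that $\NN'_S\to\NN_S$ is an isomorphism.

Consider a point of $\NN_S$ with values in an affinoid algebra $R$, lying over a chart. A lift to $\NN'_S$ is a $z$-stable direct summand of $(P_1^{-N'}L/P_1^{N'}L)\otimes R$ which satisfies \eqref{newbound}. All the inclusions can be read in $(W^{-c}L/W^cL)\otimes R$ for large $c$. This module is the direct sum of its primary parts at the distinct roots $y\in K$ of $W$. We indicate these parts by a subscript $y$.

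At $y\notin Y$ we must have $L'_y=L_y$. At $y\in Y$ the polynomial $P'$ is invertible, so \eqref{newbound} says that
$$L'_y=(b\sigma L')_y.$$
If $y=y_1^q$ with $y_1\in Y$, the right side is determined by the Frobenius pullback of $L'_{y_1}$. Otherwise it equals $(b\sigma L)_y$. Since $|y_1|>|y|$, these equations determine the $L'_y$ one after another, in order of decreasing $|y|$. So there is at most one lift.

The same recursion constructs a lift. Indeed, Frobenius pullback takes $z$-stable direct summands to $z$-stable direct summands. By \eqref{bound}, $(b\sigma L)_y$ lies between $(z-y)^{nN}L_y$ and $(z-y)^{-nN}L_y$. So each step of the recursion increases by at most $nN$ the exponent needed to compare $(b\sigma L')_y$ with $L_y$. Any root of $W$ is reached in at most $\#Y+1$ steps, so this exponent never exceeds $N'$. At $y\in Y$ this gives the required bound between $L'$ and $L$. At the roots of $P'$ it gives \eqref{newbound}.
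\end{proof}

\begin{proof}[Proof of Theorem \ref{thC}]
Compose the finite morphism $\Sht_{U,S}\to\MM_S$ with the morphism of Proposition \ref{merge}. The last assertion is Example \ref{example}.
\end{proof}

\begin{thebibliography}{BGR}

\bibitem[An]{An} G. Anderson, \emph{Torsion points on Jacobians of quotients of Fermat curves and $p$-adic soliton theory}, Invent. Math. 118 (1994).

\bibitem[AH]{AH} E. Arasteh Rad and U. Hartl, \emph{Local $\mathbb P$-shtukas and their relation to global $\mathfrak G$-shtukas}, M\"unster J. Math. 7 (2014).

\bibitem[Be1]{Be1} V. Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Math. Surveys Monogr. 33, AMS, 1990.

\bibitem[Be2]{Be2} V. Berkovich, \emph{Vanishing cycles for formal schemes II}, Invent. Math. 125 (1996).

\bibitem[BGR]{BGR} S. Bosch, U. G\"untzer and R. Remmert, \emph{Non-Archimedean analysis}, Springer, 1984.

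\bibitem[DL]{DL} P. Deligne and G. Lusztig, \emph{Representations of reductive groups over finite fields}, Ann. of Math. 103 (1976).

\bibitem[GL]{GL} A. Genestier and V. Lafforgue, \emph{Th\'eorie de Fontaine en \'egales caract\'eristiques}, Ann. Sci. \'Ec. Norm. Sup\'er. 44 (2011).

\bibitem[Haa]{Haa} B. Haastert, \emph{Die Quasiaffinit\"at der Deligne--Lusztig-Variet\"aten}, J. Algebra 102 (1986).

\bibitem[Han]{Han} D. Hansen, \emph{On the supercuspidal cohomology of basic local Shimura varieties}, preprint.

\bibitem[Ha]{Ha} U. Hartl, \emph{Period spaces for Hodge structures in equal characteristic}, Ann. of Math. 173 (2011).

\bibitem[HV1]{HV1} U. Hartl and E. Viehmann, \emph{The Newton stratification on deformations of local $G$-shtukas}, J. Reine Angew. Math. 656 (2011).

\bibitem[HV2]{HV2} U. Hartl and E. Viehmann, \emph{The generic fiber of moduli spaces of bounded local $G$-shtukas}, J. Inst. Math. Jussieu 22 (2023).

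\bibitem[Hu]{Hu} R. Huber, \emph{\'Etale cohomology of rigid analytic varieties and adic spaces}, Vieweg, 1996.

\bibitem[Ki]{Ki} R. Kiehl, \emph{Theorem A und Theorem B in der nichtarchimedischen Funktionentheorie}, Invent. Math. 2 (1967).

\bibitem[LH]{LH} S. D. Li-Huerta, \emph{Local-global compatibility over function fields}, preprint, 2023.

\bibitem[MP]{MP} M. Maculan and J. Poineau, \emph{Notions of Stein spaces in non-Archimedean geometry}, J. Algebraic Geom. 30 (2021).

\bibitem[PR]{PR} G. Pappas and M. Rapoport, \emph{Twisted loop groups and their affine flag varieties}, Adv. Math. 219 (2008).

\bibitem[RV]{RV} M. Rapoport and E. Viehmann, \emph{Towards a theory of local Shimura varieties}, M\"unster J. Math. 7 (2014).

\bibitem[RZ]{RZ} M. Rapoport and Th. Zink, \emph{Period spaces for $p$-divisible groups}, Ann. of Math. Stud. 141, Princeton, 1996.

\bibitem[Ri]{Ri} T. Richarz, \emph{Affine Grassmannians and geometric Satake equivalences}, Int. Math. Res. Not. (2016).

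\bibitem[SW]{SW} P. Scholze and J. Weinstein, \emph{Berkeley lectures on $p$-adic geometry}, Ann. of Math. Stud. 207, Princeton, 2020.

\bibitem[SeW]{SeW} G. Segal and G. Wilson, \emph{Loop groups and equations of KdV type}, Publ. Math. IH\'ES 61 (1985).

\bibitem[Te]{Te} M. Temkin, \emph{On local properties of non-Archimedean analytic spaces}, Math. Ann. 318 (2000).

\bibitem[Ya]{Ya} J. Yang, \emph{Steinness of the basic $\GL_n$ local Shimura tower in odd rank}, arXiv:2609.22921.

\bibitem[Zhu]{Zhu} X. Zhu, \emph{An introduction to affine Grassmannians and the geometric Satake equivalence}, IAS/Park City Math. Ser. 24, AMS, 2017.

\end{thebibliography}

\end{document}
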